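\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm0}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cor0}[thm0]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem0}[thm0]{Remark}

\title{Infinite Galois covers of curves with prescribed rational fibers}
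\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinite towers of covers of a curve in which all the points above a
given one are rational over a fixed number field. We show that such a tower
exists over every curve of genus at least two and for every non-empty finite set
of points, if ramification of index two is allowed at these points. As a
consequence, a point fixed by a non-trivial automorphism splits completely in an
infinite \'etale tower, after an extension of the ground field whose degree is
bounded in terms of the genus.
\end{abstract}
\maketitle

\section*{Introduction}

Let $C$ be a smooth, projective, geometrically connected curve over a field $K$,
and let $\Sigma\subset C(K)$ be a non-empty finite set. We denote by
$\pi_1(C;\Sigma)$ the Galois group of the maximal \'etale cover of $C$ in which
every point of $\Sigma$ splits completely. For $\Sigma=\{P\}$, this is the
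\emph{$K$-rational geometric fundamental group} of Frey, Kani and
V\"olklein~\cite{FKV}. The basic problem is to decide for which pointed curves
it is infinite.

Over finite fields, examples come from Shimura curves, as shown by
Ihara~\cite{Ih}. Further examples, over finite fields and over fields containing
all roots of unity, were given in~\cite{FKV}. Number fields are harder. By a
theorem of Katz and Lang~\cite{KL}, all the open subgroups of $\pi_1(C;\Sigma)$
then have finite abelianization; in particular the group is finite in genus $0$
and $1$. Recently, Keller and Pagano~\cite{KP} used the Golod--Shafarevich method
to construct curves over $\QQ$ with infinite towers, and they raised the genus
by means of ramified double covers. These existence results leave open what
happens when the curve and the points are given in advance.

In this article we solve this problem for all curves of genus at least two and
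all sets of points, when simple ramification is allowed at the chosen points. In
the \'etale case we solve it for all the points with a non-trivial stabilizer.
We allow a finite extension of the ground field, and we make no assumption on
the reduction of the curve or on its Jacobian. In the following statements, $k$
is any field of characteristic zero.

\begin{thm0}\label{thm:main1}
Let $B$ be a curve of genus $h\ge1$ over $k$, let $T\subset B(k)$ be a set of
$n\ge1$ points, with $(h,n)\ne(1,1)$, and let $p$ be a prime. Then there exist a
finite extension $K/k$ and an infinite Galois pro-$p$ extension of $K(B)$ such
that
\begin{enumerate}[\rm(i)]
\item it is regular over $K$ and unramified outside $T$, and
\item every place above $T$ has residue field $K$ and ramification index
dividing $p$.
\end{enumerate}
The degree $[K:k]$ is bounded in terms of $h$, $n$ and $p$.
\end{thm0}

\begin{thm0}\label{thm:main2}
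Let $C$ be a curve of genus $g\ge2$ over $k$, and let $P\in C(k)$ be fixed by a
non-trivial automorphism of $C_{\bar k}$. Then $\pi_1(C_K;P)$ is infinite for
some finite extension $K/k$, whose degree is bounded in terms of $g$.
\end{thm0}

Theorem~\ref{thm:main2} applies to the Weierstrass points of all hyperelliptic
curves of genus at least two, to the cusps of the Fermat curves of degree at
least $4$, and to the cusps of the modular curves $X(N)$, $N\ge7$. More
generally, together with the Riemann--Hurwitz formula it gives the following.

\begin{cor0}\label{cor:main}
Let $C$ be a curve of genus $g\ge2$ over $\overline{\QQ}$ which is a ramified
Galois cover of another curve. Then there exist a number field $K$ of definition
of $C$ and an infinite tower $\cdots\to C_2\to C_1\to C$ of geometrically
connected \'etale Galois covers over $K$ such that
\[
\#C_i(K)\ \ge\ \frac{g(C_i)-1}{g-1}\qquad\text{for all }i.
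\]
\end{cor0}

As in~\cite{KP}, infiniteness comes from the Golod--Shafarevich inequality. We
use it with infinitely many relations of increasing depth, as in~\cite{Wi,HMR}.
The main point is to count these relations geometrically. The Galois image in
the automorphism group of the pro-$p$ fundamental group of $B\setminus T$ grows
no faster than the fundamental group of the curve with \emph{one puncture fewer}.
On the other hand, giving order $p$ to all the loops around $T$ costs less than
filling in one puncture. The first assertion is a form of the injectivity
theorems for braid groups of Ihara--Kaneko~\cite{IK},
Nakamura--Takao--Ueno~\cite{NTU} and Takao~\cite{Ta}. We prove the version we
need in \S\ref{sec:aut}.

\begin{rem0}\label{rem:limits}
Neither the ramification in Theorem~\ref{thm:main1} nor the hypothesis on $P$ in
Theorem~\ref{thm:main2} can be omitted for arbitrary $k$, see
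Proposition~\ref{prop:generic}. We do not know whether every point of every
curve of genus at least two over a number field splits in an infinite \'etale
tower after some finite extension. We also do not determine when one can take
$K=k$.
\end{rem0}

\section{Preliminaries}\label{sec:prel}

Unless otherwise stated, curves are smooth, projective and geometrically
connected. The absolute Galois group of $K$ is denoted by $G_K$. Subgroups of
profinite groups are closed, and generation is understood topologically. The
group $\pi_1(C;\Sigma)$ is the quotient of the \'etale fundamental group
$\pi_1(C)$ by the normal subgroup generated by the decomposition groups of the
points of $\Sigma$. The corresponding covers have rational points, so they are
geometrically connected. Hence, if $\pi_1(C;\Sigma)$ is infinite, it remains so
after any extension of the ground field.

\begin{lem}\label{lem:transfer}
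Let $f:C'\to C$ be a non-constant morphism of curves over $K$, and let
$\Sigma\subset C(K)$ and $\Sigma'\subset C'(K)$ be non-empty finite sets.
\begin{enumerate}[\rm(i)]
\item\label{lem:up} If $f(\Sigma')\subset\Sigma$ and $\pi_1(C;\Sigma)$ is
infinite, then $\pi_1(C';\Sigma')$ is infinite.
\item\label{lem:down} If $f$ is \'etale, $f^{-1}(\Sigma)\subset\Sigma'$ and
$\pi_1(C';\Sigma')$ is infinite, then $\pi_1(C;\Sigma)$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{lem:up}, $f$ induces a homomorphism
$\pi_1(C';\Sigma')\to\pi_1(C;\Sigma)$ whose image has index at most $\deg f$. In
\eqref{lem:down}, composition with $f$ gives connected \'etale covers of $C$ of
unbounded degree in which $\Sigma$ splits completely. It also splits completely
in their Galois closures.
\end{proof}

\begin{lem}\label{lem:abh}
Let $C\to\PP^1$ and $B\to\PP^1$ be cyclic covers of prime degree $p$ over
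$\bar k$, with branch loci $S$ and $S'$, where $S'\subset S$. Let $C'$ be a
component of the normalization of $C\times_{\PP^1}B$. Then $C'\to C$ is \'etale,
and $C'\to B$ has ramification index $p$ at every point above $S\setminus S'$.
\end{lem}

\begin{proof}
By Abhyankar's lemma, the ramification index of $C'\to\PP^1$ at a point is the
least common multiple of the indices of the two covers at its images. This is
$p$ above $S$ and $1$ elsewhere.
\end{proof}

Let $\Pi$ be a free pro-$p$ group on a finite set $\cX$, and give each $x\in\cX$
a positive integral weight $w(x)$. The assignment $x\mapsto1+u_x$ embeds $\Pi$ in
the algebra $\FF_p\langle\!\langle u_x\rangle\!\rangle$, where $u_x$ has degree
$w(x)$. For $\gamma\in\Pi$, let $\deg\gamma$ be the least degree of a monomial
of $\gamma-1$, with $\deg1=\infty$. The sets $\{\deg\ge m\}$ are open normal
subgroups, and
\[
\deg[\gamma,\gamma']\ge\deg\gamma+\deg\gamma',\qquad
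\deg\gamma^p\ge p\deg\gamma .
\]
We use the weighted form of the Golod--Shafarevich theorem, see~\cite[\S4]{Er}.

\begin{thm}\label{thm:GS}
Let $(r_i)$ be a countable family of elements of $\Pi$. If
\[
1-\sum_{x\in\cX}t^{w(x)}+\sum_it^{\deg r_i}<0
\]
for some $0<t<1$, then the quotient of $\Pi$ by the normal subgroup generated by
the $r_i$ is infinite.
\end{thm}

\section{The hyperelliptic example}\label{sec:example}

Let us describe the argument in the simplest case. Let $C$ be the curve
$y^2=q(x)r(x)$, where $qr$ is square-free, $\deg q=4$ and $\deg r=2g-2\ge2$. Let
$P=(a,0)$, where $r(a)=0$. Consider the curves
\[
E:\ z^2=q(x),\qquad\qquad C':\ z^2=q(x),\quad w^2=r(x).
\]
The map $C'\to C$ given by $y=zw$ is \'etale. The map $C'\to E$ is ramified over
the two points $b_1,b_2$ with $x=a$. Hence a cover of $E$ branched only at $b_1$
and $b_2$, with index at most $2$, pulls back to an \'etale cover of $C'$, and
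so gives an \'etale cover of $C$.

The geometric pro-$2$ fundamental group of $E\setminus\{b_1,b_2\}$ is free on two
generators of weight $1$ and one generator of weight $2$. Killing the squares of
the loops around $b_1$ and $b_2$ leads to the polynomial
\[
1-2t-t^2+2t^4,
\]
which is negative at $t=0.45$. To make the fibers rational we must also kill the
action of an open subgroup of $G_k$. We will see that this takes only $O(2^m)$
relations in degree $m$, where $2$ is the rank of the fundamental group of
$E\setminus\{b_2\}$. Since $2\cdot0.45<1$, their total contribution is as small as
we wish when the open subgroup is small enough.

\section{Some groups of automorphisms}\label{sec:aut}

Let $B$, $T=\{b_1,\dots,b_n\}$ and $p$ be as in Theorem~\ref{thm:main1}. The pair
$(B,T)$ is defined over a finitely generated subfield of $k$, and the conclusion
of the theorem is stable under base change. We therefore assume that
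$k\subset\CC$. Put
\[
U:=B\setminus T,\qquad X:=U\cup\{b_1\}.
\]
Let $\Pi$ and $\pi$ be the maximal pro-$p$ quotients of $\pi_1(U_{\bar k})$ and
$\pi_1(X_{\bar k})$. We have the usual topological presentation
\[
\Pi=\langle x_1,\dots,x_{2h},c_1,\dots,c_n\mid
[x_1,x_2]\cdots[x_{2h-1},x_{2h}]\,c_1\cdots c_n=1\rangle,
\]
where $c_j$ is a loop around $b_j$. Thus $\Pi$ is free on
$\cX:=\{x_1,\dots,x_{2h},c_2,\dots,c_n\}$, and $\pi$ is its quotient by the normal
subgroup generated by $c:=c_1$. We give weight $1$ to the $x_i$ and weight $2$ to
the $c_j$.

\subsection{The weight filtration}\label{ss:weight}\mbox{}

Put $\Pi(1)=\Pi$, and let $\Pi(2)$ be generated by $[\Pi,\Pi]$ and the $c_j$. For
$m\ge3$, let $\Pi(m)$ be generated by the subgroups $[\Pi(i),\Pi(m-i)]$. The
elements of $\Pi(m)$ have degree at least $m$. Let $\pi(m)$ be the image of
$\Pi(m)$ in $\pi$, and put
\[
L:=\gr\Pi\otimes\QQ_p,\qquad \fp:=\gr\pi\otimes\QQ_p,\qquad H:=\gr_1\Pi .
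\]
We use the same letters for the generators and for their classes. Let $A$ be the
enveloping algebra of $\fp$, and let $I\subset L$ be the ideal generated by $c$.
We recall the following facts.
\begin{enumerate}[\rm(W1)]
\item $\gr\Pi$ is the free Lie algebra over $\ZZ_p$ on $\cX$, the module $\gr\pi$
is torsion-free, and $\fp=L/I$.
\item $I/[I,I]$ is a free $A$-module with basis $c$.
\item The Hilbert series of $A$ is $1/Q(t)$, where $Q(t):=1-2ht-(n-2)t^2$.
\end{enumerate}
For $n=1$ they are due to Labute~\cite{La}. For $n\ge2$, the element $c$ belongs
to a basis of $\Pi$, and they follow from the freeness of $\gr\Pi$ and Lazard
elimination; see~\cite{Ka,NTU}. In $L$ we have
\begin{equation}\label{eq:rel}
\omega+c+c_2+\dots+c_n=0,\qquad\omega:=\sum_{i=1}^h[x_{2i-1},x_{2i}].
\end{equation}

\begin{lem}\label{lem:central}
The centralizer in $\fp$ of a non-zero element $x\in\fp_1$ is $\QQ_px$. In
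particular, $\pi$ has trivial center. The centralizer of $c$ in $\Pi$ is
$\langle c\rangle$.
\end{lem}

\begin{proof}
If $n\ge2$, then $\fp$ is a free Lie algebra and the first assertion is standard.
Let $n=1$, so that $h\ge2$. After a symplectic change of basis we may suppose
that $x=x_1$. In degree $1$ the assertion holds because $\omega$ is not
decomposable in $\bigwedge^2\fp_1$. Let $J\subset\fp$ be the ideal spanned by
$\fp_{\ge2}$ and the $x_i$ with $i\ne2$. By Lazard elimination, $J$ is presented
by the generators $(\ad x_2)^lx_i$, with $i\ne2$ and $l\ge0$, and the relations
$(\ad x_2)^l\omega$, with $l\ge0$. These relations just express
$(\ad x_2)^{l+1}x_1$ in terms of the generators with $i\ge3$. Hence $J$ is free,
and the assertion follows in all degrees. Thus $\fp$ has trivial center, and so
has $\pi$ by (W1).

The centralizer of a non-trivial element of a free pro-$p$ group is procyclic.
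The element $c$ is not a $p$-th power, because $\gr_1\Pi$ is torsion-free and the
class of $c$ in $\gr_2\Pi$ is not divisible by $p$. This proves the last
assertion.
\end{proof}

Let $\cA$ be the group of automorphisms $\alpha$ of $\Pi$ for which there is
$\chi(\alpha)\in\ZZ_p^\times$ such that $\alpha(c_j)$ is conjugate to
$c_j^{\chi(\alpha)}$ for all $j$. It preserves the filtration and acts on $\pi$.
For $m\ge1$ put
\[
\cA(m):=\{\alpha\in\cA\mid \alpha(\gamma)\gamma^{-1}\in\Pi(w+m)
\text{ for all $w$ and all }\gamma\in\Pi(w)\}.
\]
These are normal subgroups with trivial intersection, and
$[\cA(m),\cA(m')]\subset\cA(m+m')$. For $\alpha\in\cA(m)$, the map
$\gamma\mapsto\alpha(\gamma)\gamma^{-1}$ induces a derivation of degree $m$ of
$\gr\Pi$. This embeds $\cA(m)/\cA(m+1)$ in the finitely generated free
$\ZZ_p$-module of such derivations, and it takes commutators to brackets. The
group $\cA/\cA(1)$ embeds in $\GL(H)\times\ZZ_p^\times$.

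Let $\Pi^{\rm ar}$ be the quotient of $\pi_1(U)$ by the kernel of
$\pi_1(U_{\bar k})\to\Pi$. It is an extension of $G_k$ by $\Pi$. Let
$Z_j\subset\Pi^{\rm ar}$ be a decomposition group at $b_j$ with inertia group
$\langle c_j\rangle$. A local parameter at $b_j$ and a compatible system of its
roots give a section $s_j:G_k\to Z_j$, so that
$Z_j=\langle c_j\rangle\rtimes s_j(G_k)$. Conjugation by $s_j$ defines a
continuous homomorphism
\[
\rho_j:G_k\to\cA .
\]

\subsection{Pushing a puncture}\label{ss:push}\mbox{}

We write $\inn(\gamma)$ for conjugation by $\gamma$. By Lemma~\ref{lem:central}
we may identify $\Inn(\pi)$ with $\pi$.

\begin{lem}\label{lem:push}
There exists a subgroup $\cD\subset\cA(1)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Its elements fix $c$ and induce inner automorphisms of $\pi$.
\item The resulting homomorphism $\cD\to\pi$ is onto, and its kernel is generated
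by $\inn(c)$.
\item It is normalized by $\rho_1(G_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The curves $X\setminus\{b\}$, $b\in X$, are the fibers of the complement of a
relative \'etale divisor in $B\times X\to X$. This family has an outer monodromy
$\mu:\pi_1(X,b_1)\to\Out(\Pi)$, see~\cite[Exp.~XIII]{SGA}. On the decomposition
group of $b_1$, it is the outer Galois action of the fiber $U$, that is, the
class of $\rho_1$. Therefore this action normalizes
$\Phi:=\mu(\pi_1(X_{\bar k}))$. Let $\cD$ be the group of automorphisms of $\Pi$
which fix $c$ and whose outer class is in $\Phi$. Since $\rho_1(G_k)$ preserves
$\langle c\rangle$, it normalizes $\cD$.

Let $\gamma$ be a loop in $X(\CC)$ based at $b_1$. Its monodromy is the
homeomorphism obtained by dragging $b_1$ along $\gamma$, see~\cite[\S4.2]{FM}. We
may choose it to be the identity on a small disk around $b_1$, and take the
boundary of this disk as the based loop $c$. We obtain an element
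$d_\gamma\in\cD$ which sends each $c_j$ to a conjugate and induces conjugation by
$\gamma^{\pm1}$ on $\pi$. In particular $d_\gamma\in\cA(1)$.

The classes of the $d_\gamma$ are dense in $\Phi$, so $\cD\to\Phi$ is onto. By
Lemma~\ref{lem:central}, its kernel is generated by $\inn(c)$. Hence $\cD$ is
generated by $\inn(c)$ and the $d_\gamma$. This proves that $\cD\subset\cA(1)$,
that (i) holds, and that $\cD\to\pi$ factors through a surjection $\Phi\to\pi$.
Since $\cA(1)$ is a pro-$p$ group, so is $\Phi$, and $\mu$ induces a surjection
$\pi\to\Phi$. A surjective endomorphism of a finitely generated profinite group
is injective. Therefore $\Phi\to\pi$ is an isomorphism, which gives (ii).
\end{proof}

\begin{lem}\label{lem:depth}
Let $d\in\cD$, let $\gamma$ be its image in $\pi$, and let $y\in H=\gr_1\pi$ be
the class of $\gamma$.
\begin{enumerate}[\rm(i)]
\item\label{lem:depthi} The derivation of degree $1$ defined by $d$ is
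$\ad y+\partial$, where
\[
\partial(L_1)\subset\QQ_pc,\qquad \partial(c_j)=0\ \ (j\ge2),\qquad
\partial(c)=-[y,c].
\]
\item\label{lem:depthii} If $d\in\cA(3)$ and $\gamma\in\pi(m)$, where $m\ge3$,
then $d\in\cA(m)$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{lem:depthi} The derivation induces $\ad y$ on $\fp$ and kills $c$. Hence
$\partial(L)\subset I$ and $\partial(c)=-[y,c]$. Moreover $I_2=\QQ_pc$. Let
$j\ge2$. Since $d(c_j)$ is conjugate to $c_j$, we have $\partial(c_j)=[z,c_j]$ for
some $z\in L_1$. As this element is in $I_3$, it also equals $[z',c]$ for some
$z'\in L_1$. Setting $c_2=\dots=c_n=0$ and using \eqref{eq:rel}, we get
$[z',\omega]=0$ in the free Lie algebra on the $x_i$. Thus $z'=0$.

\eqref{lem:depthii} We first show that an element of $\cD$ with $y=0$ lies in
$\cA(2)$. Write $\partial(x_i)=\lambda_ic$. Applying $\partial$ to \eqref{eq:rel}
gives
\[
\Big[c,\ \sum_{i=1}^h(\lambda_{2i-1}x_{2i}-\lambda_{2i}x_{2i-1})\Big]=0 .
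\]
So all the $\lambda_i$ vanish and $\partial=0$, as claimed.

Let $\pi'(l)$ be the image of $\cD\cap\cA(l)$ in $\pi$. We have $\pi'(1)=\pi$,
$\pi'(2)\supset\pi(2)$ and $[\pi'(l),\pi'(l')]\subset\pi'(l+l')$. Hence
$\pi'(l)\supset\pi(l)$ for all $l$. Therefore the given element can be written as
$d=d'\inn(c^a)$, with $d'\in\cA(m)$ and $a\in\ZZ_p$. Then $\inn(c^a)\in\cA(3)$,
that is, $a\ad c=0$ on $L$. Thus $a=0$.
\end{proof}

For each $y\in H$ we choose an element of $\cD$ with class $y$, and we denote its
derivation of degree $1$ by $\ad y+\partial_y$.

\subsection{Growth of the Galois image}\label{ss:growth}\mbox{}

\begin{lem}\label{lem:lie}
Let $\delta$ be a derivation of $L$ of degree $m\ge3$ such that
$\delta(L)\subset I$ and $\delta(c)=0$. If $\delta$ commutes with
$\ad y+\partial_y$ for every $y\in H$, then $\delta=0$.
\end{lem}

\begin{proof}
Let $I=I^1\supset I^2\supset\cdots$ be the lower central series of $I$. As a
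subalgebra of a free Lie algebra, $I$ is free. By (W2), we may therefore identify
$I^r/I^{r+1}$ with the space of Lie elements of
\[
(I/I^2)^{\otimes r}\cong A^{\otimes r}.
\]
The ring $A^{\otimes r}$ is the enveloping algebra of $\fp^{\oplus r}$, so it has
no zero divisors. For $x\in H$, let $x^{(i)}$ be its copy in the $i$-th factor,
and put $\hat x:=x^{(1)}+\dots+x^{(r)}$.

On $I/I^2=Ac$, the derivation $\ad x$ is left multiplication by $x$. Since
$\partial_y(L)\subset I$, the action of $\partial_y$ on $I/I^2$ is $A$-linear. It
sends $c$ to $-yc$, so it is right multiplication by $-y$ on $A$. Hence, on
$I^r/I^{r+1}$,
\begin{equation}\label{eq:actions}
(\ad x)(u)=\hat x\,u,\qquad \partial_y(u)=-u\,\hat y .
\end{equation}
In particular, $\partial_y$ is injective on $I$ if $y\ne0$.

We claim that, for $x\ne0$, the centralizer of $\hat x$ in $A^{\otimes r}$ is
$\QQ_p[x^{(1)},\dots,x^{(r)}]$. Write $\fp=\QQ_px\oplus\fq$, where $\fq$ is a
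graded complement. Then $\ad x$ preserves $\fq$, and it is injective on $\fq$ by
Lemma~\ref{lem:central}. The symmetrization map gives an isomorphism
\[
A^{\otimes r}\cong\QQ_p[x^{(1)},\dots,x^{(r)}]\otimes\Sym(\fq^{\oplus r})
\]
which is compatible with $\ad\hat x$. If $\theta$ and $\theta'$ are operators of
degree $1$ on graded spaces and $\theta$ is injective, then
$\theta\otimes1+1\otimes\theta'$ is injective, as one sees from the terms of
highest degree in the first factor. Thus $\ad\hat x$ is injective on
$(\fq^{\oplus r})^{\otimes l}$, and hence on $\Sym^l(\fq^{\oplus r})$, for all
$l\ge1$. The claim follows.

Let $x,y\in H$. We apply the identity $[\delta,\ad y+\partial_y]=0$ to $x$. Since
$\partial_y(x)$ is a multiple of $c$, we obtain
\begin{equation}\label{eq:commute}
\partial_y\,\delta(x)=[\delta(y),x].
\end{equation}
Suppose that $\delta(H)\ne0$. Let $r\ge1$ be maximal such that
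$\delta(H)\subset I^r$, and let $u(x)\in A^{\otimes r}$ be the class of
$\delta(x)$. By \eqref{eq:actions} and \eqref{eq:commute},
\begin{equation}\label{eq:key}
u(x)\,\hat y=\hat x\,u(y).
\end{equation}
Choose $x$ with $u(x)\ne0$, and $y$ linearly independent of $x$. Equation
\eqref{eq:key} for the pairs $(x,x)$ and $(y,y)$, together with the claim, shows
that $u(x)$ is a polynomial in the $x^{(i)}$ and $u(y)$ is a polynomial in the
$y^{(i)}$. On both sides of \eqref{eq:key}, the $x^{(i)}$ stand to the left of
the $y^{(i)}$. By the Poincar\'e--Birkhoff--Witt theorem, \eqref{eq:key} is then
an identity of commutative polynomials in $2r$ variables. It forces
$u(x)=\lambda\hat x$ for some $\lambda\in\QQ_p^\times$.

If $r\ge2$ this is impossible, since $\hat x$ is a non-zero symmetric tensor,
whereas Lie elements have zero symmetrization. If $r=1$, then
$\delta(x)\equiv\lambda[x,c]$ modulo $I^2$. So $\delta(x)$ has weight $3$, which
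contradicts $m\ge3$. Hence $\delta(H)=0$.

Finally, let $j\ge2$ and $y\ne0$. Applying $[\delta,\ad y+\partial_y]=0$ to $c_j$
now gives $\partial_y\,\delta(c_j)=0$. Therefore $\delta(c_j)=0$.
\end{proof}

Put $R_m:=2h\dim\fp_{m+1}+(n-1)\dim\fp_{m+2}$. This is an upper bound for the
dimension of the space of derivations of $\fp$ of degree $m$. For a subgroup
$G\subset\cA$ we write $G(m):=G\cap\cA(m)$. We say that $G$ is \emph{small} if the
free $\ZZ_p$-module $G(m)/G(m+1)$ has rank at most $R_m$ for all $m\ge3$.

\begin{prop}\label{prop:small}
A subgroup $G\subset\cA$ which preserves $\langle c\rangle$ and normalizes $\cD$
is small.
\end{prop}

\begin{proof}
Let $m\ge3$, let $\alpha\in G(m)$, and let $\delta$ be its derivation of degree
$m$. Suppose that $\delta$ induces zero on $\fp$. It is enough to show that
$\delta=0$.

We have $\delta(L)\subset I$. Since $\alpha$ preserves $\langle c\rangle$ and acts
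trivially on $\gr_2\Pi$, it fixes $c$, and so $\delta(c)=0$. Let $d\in\cD$, with
image $\gamma\in\pi$. The commutator $\alpha d\alpha^{-1}d^{-1}$ belongs to
$\cD\cap\cA(m+1)$, and its image in $\pi$ is $\alpha(\gamma)\gamma^{-1}$. This
image is in $\pi(m+2)$, because $\delta$ induces zero on $\fp$ and $\gr\pi$ is
torsion-free. By Lemma~\ref{lem:depth}\eqref{lem:depthii}, the commutator is in
$\cA(m+2)$. Hence $\delta$ commutes with the derivation of degree $1$ defined by
$d$, and Lemma~\ref{lem:lie} applies.
\end{proof}

\begin{cor}\label{cor:small}
The groups $\rho_j(G_k)$, $1\le j\le n$, are small.
\end{cor}

\begin{proof}
For $j=1$, use Lemma~\ref{lem:push} and Proposition~\ref{prop:small}. The
filtration of $\cA$ and the numbers $R_m$ do not depend on the numbering of $T$,
and smallness is invariant under conjugation in $\cA$. So the same holds for
every $j$.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}\label{sec:proof1}

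We retain the setting of \S\ref{sec:aut}. Let $\Lambda\subset\Pi$ be the abstract
subgroup generated by $\cX$.

\begin{lem}\label{lem:gap}
There exists $0<t<1$ such that $\sum_mR_mt^m$ converges and
\[
F(t):=1-2ht-(n-1)t^2+nt^{2p}<0 .
\]
\end{lem}

\begin{proof}
Since $2h+n\ge4$, we have $Q(1)<0$. Let $t_0\in(0,1)$ be the least positive root
of $Q$. The series $1/Q$ has non-negative coefficients, so it converges for
$0<t<t_0$. By (W3), so does $\sum R_mt^m$. The equation $Q(t_0)=0$ gives
\[
nt_0^2=1-2t_0(h-t_0)<1 .
\]
As $F(t)=Q(t)-t^2+nt^{2p}$, we obtain $F(t_0)\le t_0^2(nt_0^2-1)<0$. Any $t$
slightly smaller than $t_0$ has the required properties.
\end{proof}

\begin{prop}\label{prop:quot}
There exists an open subgroup $\cA'\subset\cA$, of index bounded in terms of $h$,
$n$ and $p$, with the following property. For any small subgroups
$G_1,\dots,G_n\subset\cA$ there is an infinite quotient $q_0:\Pi\to\Gamma_0$ such
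that
\begin{enumerate}[\rm(i)]
\item $q_0(c_j)^p=1$ for all $j$,
\item $q_0\circ\alpha=q_0$ for all $j$ and all $\alpha\in G_j\cap\cA'$, and
\item every element of $q_0(\Lambda)$ has finite order.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $t$ as in Lemma~\ref{lem:gap}. Put $\varepsilon:=-F(t)$ and
$\nu:=n\cdot\#\cX$. Choose $M\ge3$ such that
\[
\nu\sum_{m\ge M}R_mt^m<\varepsilon/2 .
\]
The group $\GL(H)\times\ZZ_p^\times$ and the groups $\cA(m)/\cA(m+1)$ have finite
rank, and this property passes to subgroups and extensions, see~\cite{DDMS}.
Hence there is an integer $e$ such that every subgroup of $\cA/\cA(M)$ is
generated by $e$ elements. Choose $N$ such that
\[
\Big(\nu e+\frac1{1-t}\Big)t^N<\varepsilon/2 .
\]
Let $\Pi'$ be an open characteristic subgroup of $\Pi$ contained in
$\{\deg\ge N\}$, and let $\cA'$ be the kernel of $\cA\to\Aut(\Pi/\Pi')$. All these
choices depend only on $h$, $n$ and $p$.

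For each $j$ we form a set $S_j\subset G_j$ as follows. For every $m\ge M$, take
at most $R_m$ elements of $G_j(m)$ which generate it modulo $G_j(m+1)$. Together
they generate $G_j(M)$. Add $e$ elements of $G_j\cap\cA'$ which generate its image
in $\cA/\cA(M)$. The subgroup generated by $S_j$ then contains $G_j\cap\cA'$.

Let $\gamma_1,\gamma_2,\dots$ be an enumeration of $\Lambda$. We define $\Gamma_0$
as the quotient of $\Pi$ by the relations
\[
c_j^p,\qquad\quad \alpha(x)x^{-1}\ \ (\alpha\in S_j,\ x\in\cX),\qquad\quad
\gamma_i^{\,p^{N+i}}\ \ (i\ge1),
\]
where $1\le j\le n$. The relation $\alpha(x)x^{-1}$ has degree at least $m$ if
$\alpha\in G_j(m)$, and at least $N$ if $\alpha\in\cA'$. Hence the left-hand side
of the inequality in Theorem~\ref{thm:GS} is at most
\[
F(t)+\nu\sum_{m\ge M}R_mt^m+\nu e\,t^N+\sum_{i\ge1}t^{N+i}<0 .
\]
Thus $\Gamma_0$ is infinite. Properties (i) and (iii) hold by construction. The
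automorphisms $\alpha$ with $q_0\circ\alpha=q_0$ form a closed subgroup, and it
contains each $S_j$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main1}}]
By Corollary~\ref{cor:small}, we may apply Proposition~\ref{prop:quot} to the
groups $G_j=\rho_j(G_k)$. Define $K$ by
\[
G_K=\bigcap_{j=1}^n\rho_j^{-1}(\cA').
\]
Then $[K:k]\le[\cA:\cA']^n$, and $q_0\circ\rho_j(\sigma)=q_0$ for all
$\sigma\in G_K$ and all $j$.

Let $\Gamma$ be the quotient of $\Gamma_0$ by its center, and let $q:\Pi\to\Gamma$
be the projection. By (iii), $\Gamma_0$ has finite abelianization. If $\Gamma$
were finite, then $[\Gamma_0,\Gamma_0]$ would be finite by Schur's theorem, and so
would $\Gamma_0$. Hence $\Gamma$ is infinite.

The preimage of $G_K$ in $\Pi^{\rm ar}$ is $\Pi\rtimes s_1(G_K)$. Since
$q\circ\rho_1(\sigma)=q$, the formula $\gamma s_1(\sigma)\mapsto q(\gamma)$ defines
a continuous homomorphism on this group. We denote it, as well as the induced
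homomorphism $\pi_1(U_K)\to\Gamma$, by $\psi$. It is onto on the geometric
fundamental group. So it defines a Galois extension of $K(B)$ with group
$\Gamma$, which is regular over $K$ and unramified outside $T$.

Let $\sigma\in G_K$ and put $z:=s_j(\sigma)s_1(\sigma)^{-1}\in\Pi$. Then
$\rho_j(\sigma)=\inn(z)\rho_1(\sigma)$. Composing with $q_0$, we get
$q_0=\inn(q_0(z))\circ q_0$. Thus $q_0(z)$ is central, and
$\psi(s_j(\sigma))=q(z)=1$. Therefore the decomposition group at $b_j$ in
$\Gamma$ coincides with the inertia group $\langle q(c_j)\rangle$, whose order
divides $p$. This is the second assertion of the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof2}

We first remove the ramification by a base change.

\begin{prop}\label{prop:multiple}
Let $B$, $T$ and $p$ be as in Theorem~{\rm\ref{thm:main1}}. Let $f:C\to B$ be a
non-constant morphism of curves over $k$, whose ramification index at every point
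above $T$ is divisible by $p$. Then there exists a finite extension $K/k$ over
which the points of $\Sigma:=f^{-1}(T)$ are rational and $\pi_1(C_K;\Sigma)$ is
infinite. Its degree is bounded in terms of $h$, $n$, $p$ and $\deg f$.
\end{prop}

\begin{proof}
Let $\psi:\pi_1((B\setminus T)_K)\to\Gamma$ be given by Theorem~\ref{thm:main1},
and enlarge $K$ so that $\Sigma\subset C(K)$. An inertia group at a point of
$\Sigma$ is mapped by $f_*$ into the $p$-th powers of an inertia group at a point
of $T$. So it is killed by $\psi$, and $\psi\circ f_*$ factors through a
homomorphism $\pi_1(C_K)\to\Gamma$. The image of the geometric fundamental group
has index at most $\deg f$, hence it is infinite.

The decomposition group of a point of $\Sigma$, which is a copy of $G_K$, is
mapped into a decomposition group of $\Gamma$ at a point of $T$. The latter has
order at most $p$. After an extension of $K$ of degree at most $p^{\#\Sigma}$, all
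these maps are trivial. The homomorphism then factors through
$\pi_1(C_K;\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main2}}]
Let $\tau$ be an automorphism of prime order $p$ which fixes $P$. Recall that
$\#\Aut(C_{\bar k})\le84(g-1)$ and that $\tau$ has at most $2g+2$ fixed points.
After an extension of $k$ of degree bounded in terms of $g$, we may suppose that
$\tau$ and its fixed points are defined over $k$. In the same way, we will suppose
that the components and the points which appear below are defined over $k$; their
number is bounded in terms of $g$. Let $h$ be the genus of $C/\langle\tau\rangle$,
and let $a_1,\dots,a_r$ be the branch points of $C\to C/\langle\tau\rangle$, where
$a_1$ is the image of $P$.

\medbreak
(a) \emph{Suppose that $h\ge1$.} The local monodromies at the $a_i$ are non-zero
elements of $\ZZ/p\ZZ$ with sum zero, so $r\ge2$. We apply
Proposition~\ref{prop:multiple} to $C\to C/\langle\tau\rangle$ and
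$T=\{a_1,\dots,a_r\}$. The resulting infinite group is a quotient of
$\pi_1(C_K;P)$.

\medbreak
(b) \emph{Suppose that $h=0$ and $p\in\{2,3\}$.} By the Riemann--Hurwitz formula,
$r=2g+2\ge6$ if $p=2$, and $r=g+2\ge4$ if $p=3$. Choose a coordinate $x$ on $\PP^1$
which is finite at the $a_i$. Let $B$ be the curve of genus one given by
\[
z^2=\prod_{i=2}^5(x-a_i)\quad\text{if }p=2,\qquad\qquad
z^3=\prod_{i=2}^4(x-a_i)\quad\text{if }p=3 .
\]
Let $T\subset B$ be the set of the $p$ points above $a_1$, and let $C'$ be as in
Lemma~\ref{lem:abh}. The map $f:C'\to B$ has ramification index $p$ at all the
points above $T$. By Proposition~\ref{prop:multiple}, $\pi_1(C'_K;f^{-1}(T))$ is
infinite for a suitable $K$. The map $C'\to C$ is \'etale, and its fiber over $P$
is contained in $f^{-1}(T)$. We conclude by
Lemma~\ref{lem:transfer}\eqref{lem:down}.

\medbreak
(c) \emph{Suppose that $h=0$ and $p\ge5$.} Then $r\ge3$, and we choose $x$ such
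that $(a_1,a_2,a_3)=(\infty,1,-1)$. The curve $B:z^p=x^2-1$ has genus
$(p-1)/2\ge2$. It is a cyclic cover of $\PP^1$ branched exactly at $a_1,a_2,a_3$.
Its unique point $O$ above $a_1$ is fixed by the involution $x\mapsto-x$. By the
case $p=2$, which is already proved, $\pi_1(B_K;O)$ is infinite for a suitable $K$.

Let $C'$ be as in Lemma~\ref{lem:abh}, and let $\Sigma'$ be the fiber of the
\'etale map $C'\to C$ over $P$. The map $C'\to B$ sends $\Sigma'$ to $O$. By
Lemma~\ref{lem:transfer}\eqref{lem:up}, $\pi_1(C'_K;\Sigma')$ is infinite, and by
Lemma~\ref{lem:transfer}\eqref{lem:down} so is $\pi_1(C_K;P)$.

\medbreak
In all three cases $p$, the genera, the numbers of marked points and the degrees
of the maps are bounded in terms of $g$. Hence so is $[K:k]$.
\end{proof}

\section{Generic points and mapping class groups}\label{sec:compl}

We now justify Remark~\ref{rem:limits}. We use the following form of the theorem
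of Katz and Lang~\cite{KL}: for a curve over a number field, the Galois
coinvariants of the abelianized geometric fundamental group are finite.

\begin{prop}\label{prop:generic}
Let $C$ be a curve over a number field $k_0$. Let $k=k_0(C)$, and let $P\in C(k)$
be the generic point. Then $\pi_1(C_K;P)$ is finite for every finite extension
$K/k$.
\end{prop}

\begin{proof}
Let $\Delta$ be the geometric fundamental group of $C$. The point $P$ gives a
homomorphism $G_K\to\pi_1(C)$ with open image $W$. It also gives a decomposition
$\pi_1(C_K)=\Delta\rtimes G_K$, in which $G_K$ acts through conjugation by $W$.
Hence $\pi_1(C_K;P)=\Delta/[W,\Delta]$. The group $W$ is the fundamental group of a
curve over a number field, with geometric fundamental group
$\Delta':=W\cap\Delta$. By the theorem of Katz and Lang, $\Delta'/[W,\Delta']$ is
finite. Since $\Delta'$ has finite index in $\Delta$, the assertion follows.
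\end{proof}

Proposition~\ref{prop:small} does not involve arithmetic, and it also has a
topological consequence.

\begin{prop}\label{prop:mcg}
Let $S$ be a compact oriented surface of genus $h\ge2$ with one boundary
component, let $\Lambda$ be its fundamental group, based on the boundary, and let
$p$ be a prime. Then $\Lambda$ has an infinite, residually finite, $p$-torsion
quotient on which a subgroup of finite index of the mapping class group of $S$
acts trivially.
\end{prop}

\begin{proof}
Take $n=1$ in \S\ref{sec:aut}, so that $\Pi$ is the pro-$p$ completion of
$\Lambda$. Let $G$ be the closure of the image of the mapping class group in
$\cA$. It fixes $c$. By the proof of Lemma~\ref{lem:push} and the Birman exact
sequence~\cite[\S4.2]{FM}, $\cD$ is the closure of the image of the normal
subgroup of mapping classes which become trivial when the boundary is capped by a
disk. Hence $G$ normalizes $\cD$, and it is small by Proposition~\ref{prop:small}.
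We apply Proposition~\ref{prop:quot} to $G$. The group $q_0(\Lambda)$ is a torsion
group which is dense in the infinite pro-$p$ group $\Gamma_0$, and the preimage of
$\cA'$ in the mapping class group acts trivially on it.
\end{proof}

\end{document}
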